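\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{letterlemma}{Lemma}
\renewcommand{\theletterlemma}{\Alph{letterlemma}}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb{D}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\st}{\le_{\mathrm{st}}}

\begin{document}

\title[Sharp integral means of the derivative]{Sharp integral means of the derivative of a conformal map with applications to weighted Dirichlet spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Conformal map, Dirichlet space, integral mean, Koebe function, Lebedev--Milin inequality, logarithmic coefficient}
\subjclass[2020]{Primary 30C55, 30C75; Secondary 30C50, 30H20}

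\begin{abstract}
It is shown that, for every real $p\ge2$ and every radius, the Koebe function has the largest $L^p$-mean of the derivative among all normalized univalent functions, and that its rotations are the only extremal functions. For even integers $p$ this is a consequence of de Branges' theorem. It follows that the Koebe function has the largest norm in each Dirichlet space $D^p_\om$ with $p\ge2$, whatever the radial weight $\om$. The proof rests on an exponentiation inequality of Lebedev--Milin type, obtained by coupling, and on an inequality for logarithmic coefficients which lies beyond the Milin inequalities.
\end{abstract}

\maketitle

\section{Introduction and main results}

For a function $f$ analytic in the unit disc $\D$ and $0<p<\infty$, write
$$
M_p(r,f)=\left(\frac1{2\pi}\int_0^{2\pi}|f(re^{i\theta})|^p\,d\theta\right)^{1/p},\quad 0<r<1.
$$
The class $\SSS$ consists of the univalent functions in $\D$ with $f(0)=0$ and $f'(0)=1$. It contains the Koebe function $k(z)=z/(1-z)^2$ and its rotations $\overline\zeta k(\zeta z)$, $|\zeta|=1$. Our general reference is \cite{Duren}.

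By a radial weight we mean an integrable function $\om\ge0$ on $[0,1)$ whose tail $\widehat\om(r)=\int_r^1\om(t)\,dt$ never vanishes. P\'erez-Gonz\'alez, R\"atty\"a and Vesikko \cite{PRV} studied conformal maps by means of the weighted Dirichlet norm
$$
\|f\|_{D^p_\om}^p=\int_\D|f'(z)|^p\om(|z|)\,dA(z)+|f(0)|^p
$$
and the quantities
\begin{align*}
\|f\|_{H^p_\om}^p&=p^2\int_\D|f(z)|^{p-2}|f'(z)|^2\,\widehat\om(|z|)\,dA(z),\\
I_{s,p,\om}(f)&=\int_0^1M_p^s(r,f')(1-r)^{s(1-\frac1p)}\om(r)\,dr.
\end{align*}
For exponents at least $2$ and weights subject to two doubling conditions, they estimated quantities of these three types, up to multiplicative constants, by weighted integrals of the maximum modulus. Since $k$ has the largest maximum modulus in $\SSS$, it is extremal for these quantities up to a constant factor. Here we remove both the constant and the doubling conditions from this last statement. This amounts to the classical question of whether
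\begin{equation}\label{eq:question}
M_p(r,f')\le M_p(r,k'),\quad 0<r<1,\quad f\in\SSS,
\end{equation}
see \cite[Chapter~7]{Duren}.

Baernstein \cite{Baernstein} proved in 1974 that $M_p(r,f)\le M_p(r,k)$ for all $p>0$ and $f\in\SSS$. For close-to-convex functions, \eqref{eq:question} is due to Clunie and Duren \cite{CD} for $p=1$, to MacGregor \cite{MacGregor} for $p\ge1$, and to Leung \cite{Leung} for all $p>0$. In the full class, Feng and MacGregor \cite{FM} obtained \eqref{eq:question} up to a constant factor when $p>\frac25$, whereas Makarov \cite{Makarov} showed that even this fails for all $p$ up to some number greater than $\frac13$. If $p$ is an even integer, then \eqref{eq:question} follows from de Branges' theorem \cite{dB} and Parseval's identity. We know of no other exponent for which a proof of \eqref{eq:question} has been published. Our main result covers every real $p\ge2$, and it allows an arbitrary non-negative power of $|f|$ as a factor.

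\begin{theorem}\label{thm:main}
Let $2\le p<\infty$, $0\le q<\infty$ and $0<r<1$. Then
$$
\int_0^{2\pi}|f(re^{i\theta})|^q|f'(re^{i\theta})|^p\,d\theta
\le\int_0^{2\pi}|k(re^{i\theta})|^q|k'(re^{i\theta})|^p\,d\theta,\quad f\in\SSS,
$$
with equality if and only if $f$ is a rotation of $k$. In particular, \eqref{eq:question} holds for all $2\le p<\infty$.
\end{theorem}

Integration with respect to $r$ gives the following consequence at once. For its second inequality one uses the theorem with the exponents $2$ and $p-2$.

\begin{corollary}\label{cor}
Let $\om$ be a radial weight, $2\le p<\infty$ and $0<s<\infty$. Then
$$
\|f\|_{D^p_\om}\le\|k\|_{D^p_\om},\quad
\|f\|_{H^p_\om}\le\|k\|_{H^p_\om},\quad
I_{s,p,\om}(f)\le I_{s,p,\om}(k),\quad f\in\SSS.
$$
Whenever one of the right hand sides is finite, it is attained only by rotations of~$k$.
\end{corollary}

The proof of Theorem~\ref{thm:main} depends on two further results, and we need some notation to state them. The $n$th coefficient of a power series $F$ is denoted by $F_n$, with $F_n=0$ for $n<0$. We write $F\ll H$ if $|F_n|\le H_n$ for all $n$, and $H\gg0$ if all coefficients of $H$ are non-negative. A series $F\gg0$ is called log-concave if $F_0>0$, its coefficient sequence has no internal zeros, and $F_n^2\ge F_{n-1}F_{n+1}$ for all $n$. Products of log-concave series are log-concave \cite{Hoggar}. For a sequence $u=(u_n)_{n\ge1}$ put
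$$
G[u]=\sum_{n=1}^\infty\frac{u_n}{n}z^n,\quad
P[u]=1+2\sum_{n=1}^\infty u_nz^n,\quad
V[u]=\sum_{n=1}^\infty\frac{1-|u_n|^2}{n}z^n.
$$
Each $f\in\SSS$ determines a sequence $c$ such that
\begin{equation}\label{eq:log}
f(z)=ze^{2G[c]},\qquad f'=P[c]e^{2G[c]}.
\end{equation}
Thus $c_n/n$ are the usual logarithmic coefficients. The Koebe function corresponds to $c_n\equiv1$, for which
$$
G[1]=\log\frac1{1-z},\qquad P[1]=\Pi=\frac{1+z}{1-z},\qquad k'=\frac{\Pi}{(1-z)^2}.
$$

Our second result is an exponentiation inequality.

\begin{theorem}\label{thm:LM}
Let $m\in\{0,1,2\}$ and $\lambda>0$, with $\lambda\ge1$ if $m\le1$. Let $U$ be log-concave, and let $Q\gg0$ satisfy $Q_0>0$ and $Q_{n+2}\le Q_n$ for $n\ge0$. For a non-negative sequence $u$ write $V=V[u]$ and
$$
F=P[u]^me^{\lambda G[u]}UQ,\quad
d=\frac{\Pi^mUQ}{(1-z)^{\lambda}},\quad
\Lambda=d\left(\lambda V+2m\frac{zV'}{\Pi}\right).
$$
\begin{itemize}
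\item[\rm(i)] For each $n\ge0$ we have $F_n^2\le d_n^2\exp(-\Lambda_n/d_n)$.
\item[\rm(ii)] Suppose that $U$ and $V$ converge in $\D$, that $d$ is log-concave, and that $d/\Pi$ is log-concave if $m\ge1$. Then
$$
\log\frac{M_2^2(r,F)}{M_2^2(r,d)}
\le-\frac1{M_2^2(r,d)}\sum_{n=0}^\infty\Lambda_nd_nr^{2n},\quad 0<r<1.
$$
\end{itemize}
\end{theorem}

For $m=0$, $\lambda=1$ and $U=Q=1$, Parts (i) and (ii) are the third and the first Lebedev--Milin inequalities, respectively \cite[Chapter~5]{Duren}. Coefficient estimates for other values of $\lambda$ are in \cite{Milin}. What matters for us in (ii) is that the bound for the logarithm of the whole integral mean is linear in the numbers $u_n^2$. An excess in one factor of H\"older's inequality can then be cancelled by a deficit in the other.

We treat Theorem~\ref{thm:LM} as a Brascamp--Lieb inequality with exponent $2$, of the kind found by Carlen, Lieb and Loss \cite{CLL}. The idea of proving such inequalities by showing that couplings contract a logarithmic Lipschitz constant is borrowed from Caputo, M\"unch and Salez \cite{CMS,CS}.

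Our third result concerns the Milin sums
$$
T_n=\sum_{i=1}^n(n+1-i)\frac{1-|c_i|^2}{i},\qquad T=\sum_{n=1}^\infty T_nz^n=\frac{V[c]}{(1-z)^2}.
$$
De Branges \cite{dB} proved that $T\gg0$. We need to know, in addition, that a large Milin sum forces later ones to be large on average.

\begin{theorem}\label{thm:Milin}
The Milin sums of each $f\in\SSS$ satisfy
$$
\sum_{i=1}^n\left(2i-n+\tfrac12\right)T_i\ge0,\quad n\in\N.
$$
\end{theorem}

As an inequality for the $|c_i|^2$, this has non-convex weights when $n\ge3$, so it is not a positive combination of Milin inequalities. Other non-convex weights have been treated with de Branges' method by Ponnusamy and Sugawa \cite{PS}.

The obstacle in Theorem~\ref{thm:main} is that $F\ll H$ does not imply $M_p(r,F)\le M_p(r,H)$ unless $p$ is even. We get around it by writing $|f/z|^q|f'|^p$ as a geometric mean of $|A|^2$ and $|B|^2$, where $A$ and $B$ are analytic functions built from the arguments of the $c_n$. One of the two may have a larger $L^2$-mean than in the Koebe case. Theorems~\ref{thm:LM} and~\ref{thm:Milin} show that the other one makes up for it.

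We do not settle \eqref{eq:question} for any $p<2$. The argument uses $(k')^{p/2-1}\gg0$, which is true only for $p\ge2$.

Theorems~\ref{thm:LM} and~\ref{thm:Milin} are proved in Sections~\ref{sec:LM} and~\ref{sec:Milin}, which are independent of each other. Theorem~\ref{thm:main} is deduced from them in Section~\ref{sec:main}.

\section{Proof of Theorem~\ref{thm:LM}}\label{sec:LM}

Let $M\ge0$. A pair $(F,F^*)$ of power series with positive coefficients is called \emph{$M$-regular} if the quotients $\widetilde F_n=F_n/F^*_n$ satisfy
$$
|\log\widetilde F_{n+1}-\log\widetilde F_n|\le M,\quad n\ge0.
$$

For integer valued random variables we write $X\st X'$ if $\mathbb P(X\ge t)\le\mathbb P(X'\ge t)$ for all $t$. This holds, in particular, when the ratio $\mathbb P(X'=t)/\mathbb P(X=t)$ is non-decreasing. If $X\st X'\st X+s$, then the quantile coupling realizes $X$ and $X'$ on one probability space so that $X\le X'\le X+s$.

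The first lemma shows that regularity survives multiplication. The coupling used for two log-concave factors goes back to Efron \cite{Efron}.

\begin{lemma}\label{lem:product}
Let $(F,F^*)$ be $M$-regular, where $F^*$ is log-concave and has non-decreasing coefficients. Then $(FH,F^*H^*)$ is $M$-regular in each of the following cases:
\begin{itemize}
\item[\rm(i)] $(H,H^*)$ is $M$-regular, and $H^*$ is log-concave or has non-increasing coefficients;
\item[\rm(ii)] $H=H^*$ is log-concave;
\item[\rm(iii)] $H=H^*\gg0$, $H_0>0$ and $H_{n+2}\le H_n$ for $n\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $J_n$ take the value $j$ with probability $F^*_{n-j}H^*_j/(F^*H^*)_n$, and put $\widetilde H_j=1$ in the cases (ii) and (iii). Then
\begin{equation}\label{eq:expectation}
\frac{(FH)_n}{(F^*H^*)_n}=\mathbb E\big(\widetilde F_{n-J_n}\widetilde H_{J_n}\big).
\end{equation}
Since $F^*_{n+1-j}/F^*_{n-j}$ is non-decreasing in $j$, we have $J_n\st J_{n+1}$. If $H^*$ is log-concave, the same argument applied to $n-J_n$ gives $J_{n+1}\st J_n+1$. If instead $H^*_{j+s}\le H^*_j$ for all $j\ge0$, where $s\in\{1,2\}$, then
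$$
\sum_{j\ge t+s}F^*_{n+1-j}H^*_j
=\sum_{j\ge t}F^*_{n+1-s-j}H^*_{j+s}
\le\sum_{j\ge t}F^*_{n-j}H^*_j,\quad t\ge0.
$$
As $(F^*H^*)_{n+1}\ge(F^*H^*)_n$, this gives $J_{n+1}\st J_n+s$.

In the cases (i) and (ii) we may therefore assume that $J_{n+1}-J_n\in\{0,1\}$. When $n$ is replaced by $n+1$, exactly one of the two indices on the right of \eqref{eq:expectation} changes, and it changes by one. In the case (iii) we may assume that $J_{n+1}-J_n\in\{0,1,2\}$, and then the index of $\widetilde F$ changes by at most one. In all cases the integrand is multiplied by a number in $[e^{-M},e^M]$.
\end{proof}

The next lemma is the analogue for correlations.

\begin{lemma}\label{lem:correlation}
Let $(F,F^*)$ and $(H,H^*)$ be $M$-regular, and let $N\in\N$. Suppose either that $w_n=\mathbf 1_{\{n=N\}}$, or that $w_n=r^{2n}\mathbf 1_{\{n\le N\}}$ and both $F^*$ and $H^*$ are log-concave. Then the numbers
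$$
\Gamma_i=\frac{\sum_nw_nF_nH_{n-i}}{\sum_nw_nF^*_nH^*_{n-i}},\quad 0\le i\le N,
$$
satisfy $|\log\Gamma_{i+1}-\log\Gamma_i|\le M$ for $0\le i<N$.
\end{lemma}

\begin{proof}
Let $X_i$ take the value $x$ with probability proportional to $w_{x+i}F^*_{x+i}H^*_x$, so that $\Gamma_i=\mathbb E(\widetilde F_{X_i+i}\widetilde H_{X_i})$. In the first case $X_{i+1}=X_i-1$. In the second case, the log-concavity of the sequence $(w_nF^*_n)$ gives $X_{i+1}\st X_i$, while that of $H^*$ gives $X_i+i\st X_{i+1}+i+1$. In both cases we may thus assume that $X_{i+1}-X_i\in\{-1,0\}$. Again exactly one of the two indices changes, and it changes by one.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{thm:LM}.}
Part (i) is trivial for $n=0$. Fix $N\in\N$, and let $w$ be the first sequence of Lemma~\ref{lem:correlation} for Part (i) and the second one for Part (ii). Consider positive variables $a_0,\dots,a_N$ and $b_1,\dots,b_N$, the former being absent if $m=0$. We collect them in a vector $x=(x_\alpha)$. Put $b_0=1$, continue both sequences constantly beyond the index $N$, and define
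$$
R=\sum_{i=0}^\infty\Pi_ia_iz^i,\qquad
F^x=R^me^{\lambda G[b]}UQ,\qquad
Z(x)=\sum_nw_n(F^x_n)^2.
$$
Let $M=M(x)$ be the largest of the numbers $|\log(a_{i+1}/a_i)|$ and $|\log(b_{i+1}/b_i)|$, $0\le i<N$.

We first show that $(F^x,d)$ is $M$-regular, and that so is $(F^x/R,d/\Pi)$ if $m\ge1$. The pair $(R,\Pi)$ is $M$-regular by definition. By the exponential formula, the quotient of the $n$th coefficients of $e^{\lambda G[b]}$ and $(1-z)^{-\lambda}$ is the expectation of $\prod_\gamma b_{|\gamma|}$. Here $\gamma$ runs over the cycles of a random permutation of $n$ elements, a permutation with $l$ cycles having probability proportional to $\lambda^l$. Such a permutation of $n+1$ elements is obtained from one of $n$ elements by adding a fixed point with probability $\lambda/(n+\lambda)$, and otherwise inserting the new element after a uniformly chosen old one \cite[Section~3.1]{Pitman}. This multiplies the product by $b_{i+1}/b_i$ for some $i\ge0$. Hence $(e^{\lambda G[b]},(1-z)^{-\lambda})$ is $M$-regular.

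If $m\le1$, we start from this last pair. If $m=2$, we start from its product with $(R,\Pi)$, which is $M$-regular by Lemma~\ref{lem:product}(i). The second member of the starting pair is $(1-z)^{-\lambda}$ with $\lambda\ge1$, or $(1+z)(1-z)^{-1-\lambda}$. It is log-concave with non-decreasing coefficients, and both properties persist under multiplication by $\Pi$ and $U$. We may therefore use Lemma~\ref{lem:product} to multiply by a remaining factor $R$ where required, then by $U$, and finally by $Q$. This proves the claimed regularity.

Now let $\mathcal N_\alpha(x)=x_\alpha\,\partial\log Z(x)/\partial x_\alpha>0$ and $\mathcal N^*_\alpha=\mathcal N_\alpha(1)$, where $1=(1,\dots,1)$. Fix $\rho>2$ and put
$$
\Psi(x)=\log\frac{Z(x)}{Z(1)}-\frac1\rho\sum_\alpha\mathcal N^*_\alpha(x_\alpha^\rho-1),\qquad
x'_\alpha=\left(\frac{\mathcal N_\alpha(x)}{\mathcal N^*_\alpha}\right)^{1/\rho}.
$$
Since $Z$ is a polynomial with non-negative coefficients, Jensen's inequality gives
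$$
\log\frac{Z(x')}{Z(x)}\ge\sum_\alpha\mathcal N_\alpha(x)\log\frac{x'_\alpha}{x_\alpha}.
$$
Moreover, $x'_\alpha$ maximizes $t\mapsto\mathcal N_\alpha(x)\log t-\mathcal N^*_\alpha t^\rho/\rho$. It follows that $\Psi(x')\ge\Psi(x)$.

On the other hand,
$$
\frac{\partial Z}{\partial b_i}=\frac{2\lambda}{i}\sum_nw_nF^x_nF^x_{n-i},\qquad
\frac{\partial Z}{\partial a_i}=2m\Pi_i\sum_nw_nF^x_n(F^x/R)_{n-i}.
$$
Let $\Gamma_i$ and $\Gamma^\circ_i$ be the numbers of Lemma~\ref{lem:correlation} for the first pair $(F^x,d)$ and the second pairs $(F^x,d)$ and $(F^x/R,d/\Pi)$, respectively. Then
$$
(b'_i)^\rho=b_i\frac{\Gamma_i}{\Gamma_0},\qquad
(a'_i)^\rho=a_i\frac{\Gamma^\circ_i}{\Gamma_0},\quad 0\le i\le N,
$$
and consequently $M(x')\le\frac2\rho M(x)$.

Iterate the map $x\mapsto x'$. Then $M\to0$, and so $b_i\to1$ because $b_0=1$. If $m\ge1$, then $Z$ is homogeneous of degree $2m$ in $a$. Hence after each step we have
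$$
\sum_i\mathcal N^*_{a_i}a_i^\rho=2m=\sum_i\mathcal N^*_{a_i},
$$
and thus also $a_i\to1$. We conclude that $\Psi(x)\le\Psi(1)=0$. By letting $\rho\to2$ we get
$$
\log\frac{Z(x)}{Z(1)}\le\frac12\sum_\alpha\mathcal N^*_\alpha(x_\alpha^2-1),
$$
and by continuity this remains true for non-negative $x$.

Finally, take $a_0=1$ and $a_i=b_i=u_i$ for $1\le i\le N$. Since $G[u^2]-G[1]=-V$ and $P[u^2]-\Pi=-2zV'$, the right hand side equals
$$
-\frac{\sum_nw_nd_n\Lambda_n}{\sum_nw_nd_n^2}.
$$
This is (i) for the first choice of $w$. For the second choice, (ii) follows by letting $N\to\infty$. \hfill$\Box$

\section{Proof of Theorem~\ref{thm:Milin}}\label{sec:Milin}

We use de Branges' theorem in the form given by Weinstein \cite{Weinstein}. The positivity assertion in the next lemma is equivalent to the Askey--Gasper inequality \cite{AG} used by de Branges, see \cite{KS}.

\begin{letterlemma}\label{lem:Weinstein}
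For $t>0$ let $w=k^{-1}(e^{-t}k(z))$, and put
$$
T^{\mu,t}=\frac1z\,\frac{e^tw^{\mu+1}}{1-w^2}=\frac{w^\mu}{(1-z)^2}\,\frac{1-w}{1+w},\quad \mu\in\N.
$$
Then $T^{\mu,t}\gg0$. Moreover, for each $f\in\SSS$ there are measurable functions $h_\mu\ge0$, independent of $n$, such that
$$
T_n=\int_0^\infty\sum_{\mu=1}^nh_\mu(t)\,T^{\mu,t}_n\,dt,\quad n\in\N.
$$
\end{letterlemma}

We also need an inequality between sums of Legendre polynomials and the Dirichlet kernel.

\begin{lemma}\label{lem:Legendre}
Let $0<\vartheta<\pi$, $\Delta=1-2z\cos\vartheta+z^2$ and $\mu\ge1$. Then
$$
\mu\frac{\Pi}{\sqrt\Delta}+\frac{1+z}{2\Delta}\gg0.
$$
\end{lemma}

\begin{proof}
Write $\sigma=\Pi/\sqrt\Delta$, $S=\sin\frac\vartheta2$, $C=\cos\frac\vartheta2$ and $\kappa=n+\frac12$. The $n$th coefficient of $(1+z)/\Delta$ is $(\sin\kappa\vartheta)/S$. It therefore suffices to show that $\sigma_n\ge0$ for all $n$, and that $S\sigma_n\ge\frac12$ whenever $\kappa\vartheta>\pi$.

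For $0\le x\le\frac\pi2$ define $\varphi\in[\vartheta,\pi]$ by $\cos\frac\varphi2=C\sin x$. Then $1-2z\cos\varphi+z^2=(1+z)^2-4zC^2\sin^2x$, and an elementary integration gives
$$
\sigma(z)=\frac2\pi\int_0^{\pi/2}\frac{(1+z)^2\,dx}{(1-z)(1-2z\cos\varphi+z^2)}.
$$
The $n$th coefficient of the integrand is
$$
\frac{\sin^2\frac{(n+1)\varphi}2+\sin^2\frac{n\varphi}2}{\sin^2\frac\varphi2}
=\frac{1-\cos\kappa\varphi\cos\frac\varphi2}{\sin^2\frac\varphi2}
\ge\frac1{1+C\sin x}.
$$
Integration yields $S\sigma_n\ge\vartheta/\pi$. This proves the positivity, and it settles the case $\vartheta\ge\frac\pi2$.

Let now $\vartheta<\frac\pi2$ and $\kappa\vartheta>\pi$. The function $\sigma$ is meromorphic in the plane slit along the two rays $z=e^{y\pm i\vartheta}$, $y\ge0$, and it is $O(1/|z|)$ at infinity. Its only pole is at $1$, with principal part $1/(S(1-z))$. On the rays we have
$$
|\Pi|^2=\frac{\cosh y+\cos\vartheta}{\cosh y-\cos\vartheta}\le\frac{C^2}{S^2},\qquad
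|\Delta|=(e^y-1)|1-e^{y+2i\vartheta}|\ge4SCye^y.
$$
By deforming the contour in Cauchy's formula onto the rays, we obtain
$$
|S\sigma_n-1|\le\frac{2C}\pi\int_0^\infty\frac{e^{-\kappa y}\,dy}{\sqrt{4SCy}}
=\sqrt{\frac{C}{\pi\kappa S}}\le\sqrt{\frac2{\pi\kappa\vartheta}}<\frac{\sqrt2}{\pi}<\frac12.\qedhere
$$
\end{proof}

\noindent\emph{Proof of Theorem~\ref{thm:Milin}.}
For a series $T=V/(1-z)^2$ and a real number $\gamma$, put
\begin{equation}\label{eq:W}
W[\gamma]=(zT)'-\gamma\Pi T=k'\left((1-\gamma)V+\frac{zV'}{\Pi}\right).
\end{equation}
The sum in the theorem is the $n$th coefficient of $W[\frac12]/(1-z)$. It is linear in $T$, and $T^{\mu,t}_i=0$ for $i<\mu$. By Lemma~\ref{lem:Weinstein} it is therefore enough to consider $T=T^{\mu,t}$. Then $V=w^\mu s$, where
$$
s=\frac{1-w}{1+w}=(1+4e^{-t}k)^{-1/2}=\frac{1-z}{\sqrt\Delta},\qquad e^{-t}=\sin^2\frac\vartheta2.
$$
From $zk'/\Pi=k$ we get $zw'/\Pi=ws$ and $zs'/\Pi=-\frac12s(1-s^2)$. Hence
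$$
\frac V2+\frac{zV'}\Pi=V\left(\mu s+\frac{s^2}2\right),
$$
that is,
$$
\frac{W[\frac12]}{1-z}=T^{\mu,t}\left(\mu\frac\Pi{\sqrt\Delta}+\frac{1+z}{2\Delta}\right).
$$
Both factors have non-negative coefficients by Lemmas~\ref{lem:Weinstein} and~\ref{lem:Legendre}. \hfill$\Box$

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We will repeatedly use the fact that the coefficients of $F=(1+z)^a(1-z)^{-b}$ satisfy
\begin{equation}\label{eq:rec}
(n+1)F_{n+1}=(a+b)F_n+(n-1+b-a)F_{n-1},\quad n\ge0.
\end{equation}
The first lemma verifies the hypotheses of Theorem~\ref{thm:LM} for the series we shall meet.

\begin{lemma}\label{lem:logconcave}
\begin{itemize}
\item[\rm(i)] If $a\ge0$ and $b\ge a+2$, then $F=(1+z)^a(1-z)^{-b}$ is log-concave.
\item[\rm(ii)] If $0\le\nu\le\frac12$, then $Q=\Pi^\nu$ satisfies $0\le Q_{n+2}\le Q_n$ for $n\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
Observe that $\Pi^a\gg0$ for all $a\ge0$, because $\log\Pi=2\sum_{n\text{ odd}}z^n/n$.

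(i) Let $\beta=b-a\ge2$. The coefficients of $F=\Pi^a(1-z)^{-\beta}$ are positive. Put $\delta_n=F_n^2-F_{n-1}F_{n+1}$ and $\eta_n=F_n^2-F_{n-1}^2$. By \eqref{eq:rec},
$$
(n+1)\delta_n+(n-2+\beta)\delta_{n-1}=\eta_n,\quad n\ge1.
$$
Thus $\delta_0=1$, $2\delta_1=(a+b)^2-\beta\ge0$, and
$$
n(n+1)\delta_n=n\eta_n-(n-2+\beta)\eta_{n-1}+(n-2+\beta)(n-3+\beta)\delta_{n-2},\quad n\ge2.
$$
It suffices to prove that $n\eta_n\ge(n-2+\beta)\eta_{n-1}$. Write $\eta_n=(F_n-F_{n-1})L_n$, where $L=(1+z)F$. The first factor is positive and non-decreasing, since $(1-z)^2F\gg0$. The second satisfies $nL_n\ge(n-2+\beta)L_{n-1}$, since $(1-z)L'-(\beta-1)L=2(a+1)F\gg0$.

(ii) For $F=(1-z^2)\Pi^\nu$, the recurrence reads $(n+1)F_{n+1}=2\nu F_n+(n-3)F_{n-1}$. Hence $F_1=2\nu$ and $F_2=2\nu^2-1\le0$, and then $F_n\le0$ for all $n\ge2$ by induction.
\end{proof}

Next we derive from Theorem~\ref{thm:Milin} the two positivity statements that will be used.

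\begin{proposition}\label{prop:positive}
Let $T$ be the series of Milin sums of $f\in\SSS$, and let $W[\gamma]$ be as in \eqref{eq:W}.
\begin{itemize}
\item[\rm(i)] If $0<\beta\le1$, then $(1-z)^{-\beta}\,W[\frac\beta2]\gg0$.
\item[\rm(ii)] If $0<\nu<\frac12$, $\e=\nu^2(2+\nu)(1-2\nu)$ and $E=\Pi^\nu(1-z)^\e$, then $E\gg0$ and $E\,W[\frac\e2]\gg0$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $E$ be any series. Suppose that a non-increasing sequence $\rho_l\ge0$ satisfies
\begin{equation}\label{eq:criterion}
E_l\ge\rho_l\quad\text{and}\quad\gamma(\Pi E)_l\le(l+\tfrac12)\rho_l,\quad l\ge0.
\end{equation}
Then
$$
(E\,W[\gamma])_n=\sum_{i+l=n}T_i\big((i+1)E_l-\gamma(\Pi E)_l\big)
\ge\sum_{i+l=n}T_i\,(i-l+\tfrac12)\rho_l.
$$
The factor $i-l+\frac12$ is positive exactly when $l\le\lfloor n/2\rfloor$. So the last sum is at least $\rho_{\lfloor n/2\rfloor}$ times the sum in Theorem~\ref{thm:Milin}, and thus $E\,W[\gamma]\gg0$.

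(i) For $E=(1-z)^{-\beta}$ we have $\beta(\Pi E)_l=(2l+\beta)E_l$, and \eqref{eq:criterion} holds with $\rho_l=E_l$.

(ii) We verify \eqref{eq:criterion} with $\rho_l=\e(\Pi E)_l/(2l+1)$. Write $\alpha=2\nu-\e\in(0,1)$ and $\e=\nu^2y$, where $y=2-3\nu-2\nu^2$. By \eqref{eq:rec},
\begin{equation}\label{eq:recE}
(l+1)E_{l+1}=\alpha E_l+(l-1-\e)E_{l-1}.
\end{equation}
Put $h_l=(2l+1)E_l-\e(\Pi E)_l$. We have to show that $E\gg0$, that $\rho_l$ is non-increasing, and that $h_l\ge0$.

Since $E_1=\alpha$ and $2E_2=\alpha^2-\e$, we have
\begin{align*}
2h_2&=(5-\e)(\alpha^2-\e)-4\e(1+\alpha)\\
&=20\nu^2-\e(9+28\nu+4\nu^2)+\e^2(10+4\nu-\e).
\end{align*}
The inequalities $\e\le4\nu$, $y^2\ge4-12\nu$ and $\nu<\frac12$ now give
$$
\frac{2h_2}{\nu^2}\ge2-29\nu+134\nu^2-52\nu^3\ge2-29\nu+108\nu^2>0.
$$
In particular $E_2>0$, and \eqref{eq:recE} shows that $0\le E_l\le1$ for all $l$.

The inequality $\rho_{l+1}\le\rho_l$ is equivalent to $(2l+1)(E_l+E_{l+1})\le2(\Pi E)_l$. For $l=0$ it reads $1+\alpha\le2$. For $l\ge1$ we use the identity $(1+z)E'=\nu E+(\nu-\e)\Pi E$ together with $(\Pi E)_l\ge2\ge2E_l$ to get
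$$
(2l+1)(E_l+E_{l+1})\le E_l+2\big((1+z)E'\big)_l\le2E_l+(\Pi E)_l\le2(\Pi E)_l.
$$

It remains to consider $h_l$ for $l\ne2$. Let $\Sigma=E/(1-z^2)$. Logarithmic differentiation of $E$ yields
$$
h_l=(1-\e)E_l+4(\nu-\e)\Sigma_{l-1}-4\e\Sigma_{l-2}.
$$
Hence $h_0,h_1\ge0$, and it suffices to prove that $t_l=\Sigma_{l+1}/\Sigma_l$ satisfies
\begin{equation}\label{eq:t}
t_l\ge t_*=\frac{\e}{\nu-\e}=\frac{\nu y}{1-\nu y},\quad l\ge1.
\end{equation}
Here $t_*\le\frac12$, because $\nu y\le\nu(2-3\nu)\le\frac13$. By \eqref{eq:rec},
$$
t_0=\alpha,\qquad t_l=\frac\alpha{l+1}+\left(1-\frac\e{l+1}\right)\frac1{t_{l-1}}.
$$
Therefore $t_{l+2}=\Phi_l(t_l)$ for an increasing function $\Phi_l$, and
$$
\Phi_l(t)\ge\frac\alpha{l+3}+\frac{t}{1+\alpha t/(l+2)},\quad 0<t\le\frac1\alpha.
$$
The right hand side is at least $t$ when $t\le\frac12$. So $t_l\ge t_*$ implies $t_{l+2}\ge t_*$, and only $l=1,2$ need to be checked.

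First, $t_1=(1+E_2)/\alpha\ge1$. Next, $t_2\ge\alpha\big(\frac13+\frac2{2+\alpha^2}\big)$. If $\alpha\ge\frac12$, this gives $t_2\ge\alpha\ge t_*$. If $\alpha<\frac12$, it gives $t_2\ge\frac{11}9\alpha$, while
$$
\frac\alpha{t_*}=\frac{(2-\nu y)(1-\nu y)}{y}\ge\frac2{2-3\nu}-3\nu\ge2\sqrt2-2>\frac9{11}.
$$
This proves \eqref{eq:t}.
\end{proof}

The last lemma explains the choice of $\e$.

\begin{lemma}\label{lem:scalar}
Let $\nu$ and $\e$ be as in Proposition~\ref{prop:positive}{\rm(ii)}, and put
$$
g=\frac{4\nu(1-2\nu)}{1-\nu},\qquad \tau=\frac{g-\e}2.
$$
Then $0\le\tau\le2\nu$. Further, let $\lambda\ge2+2\nu$, $u\ge0$, $v=\max\{2u-1,0\}$ and
$$
b=1-\frac{\e(1-u)+\tau(1-v)}{\lambda}.
$$
Then $b\ge0$ and $\lambda(1-b^2)\ge g(1-u^2)$.
\end{lemma}

\begin{proof}
We have $\e\le g\le4\nu<2$, which gives the bounds for $\tau$ and $b$. With $x=\e(1-u)+\tau(1-v)$, the inequality to be proved is
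$$
\frac{x^2}\lambda\le2x-g(1-u^2).
$$
If $u\ge\frac12$, then $x=g(1-u)$ and the right hand side equals $g(1-u)^2$, so the assertion follows from $g\le\lambda$.

If $u\le\frac12$, then $x=(\e+\tau)(1-u)+\tau u$ and the right hand side equals $\e(1-u)^2+2\tau u^2$. By the Cauchy--Schwarz inequality it is enough to have $(\e+\tau)^2/\e+\tau/2\le\lambda$. Since $1-2\nu\le(1-\nu)^2$,
$$
\frac{(\e+\tau)^2}{\e}
=\frac{1-2\nu}{2+\nu}\left(\frac2{1-\nu}+\frac{\nu(2+\nu)}2\right)^2
\le\frac{\big(2+\nu(1-\nu)(1+\frac\nu2)\big)^2}{2+\nu}\le2+\nu.
$$
As $\tau/2\le\nu$, the proof is complete.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{thm:main}.}
Write $p=2j+2\nu$, where $j\in\N$ and $0\le\nu<1$. If $0<\nu<\frac12$, let $\e$, $g$ and $\tau$ be as in Lemma~\ref{lem:scalar}. Otherwise let $\e=g=\tau=0$. Put
$$
U=(k')^{j-1},\qquad d=\frac{(k')^{p/2}}{(1-z)^q}=\frac{U\,\Pi^{1+\nu}}{(1-z)^{2+2\nu+q}}.
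$$
Then $|d|^2=|k/z|^q|k'|^p$. The series $\Pi$ and $U$ are log-concave, and so are $d$ and $d/\Pi$ by Lemma~\ref{lem:logconcave}(i). We abbreviate $\|F\|=M_2(r,F)$ and, for real series, $\langle F,H\rangle=\sum_nF_nH_nr^{2n}$.

Let $f\in\SSS$, let $c$ be as in \eqref{eq:log}, and put
$$
u_n=|c_n|,\qquad v_n=\max\{2u_n-1,0\}\le u_n^2,\qquad V=V[u].
$$
Since $\limsup u_n^{1/n}\le1$, all the series below converge in $\D$. Since $T\gg0$, we have $W[0]\gg0$, and the coefficients of $W[\gamma]$ are non-increasing functions of $\gamma$.

\smallskip

\emph{The factorization.} Let $s_n=4u_n$ for odd $n$ and $s_n=2v_n$ for even $n$. Define
$$
H=\sum_{c_n\ne0}\frac{s_n}{n}\,\frac{c_n}{|c_n|}\,z^n,\quad
A=e^{qG[c]}(f')^je^{\nu H},\quad
B=e^{qG[c]}(f')^{j+1}e^{-(1-\nu)H}.
$$
Then $|f/z|^q|f'|^p=|A|^{2(1-\nu)}|B|^{2\nu}$. By H\"older's inequality it suffices to prove that
\begin{equation}\label{eq:goal}
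(1-\nu)\log\frac{\|A\|^2}{\|d\|^2}+\nu\log\frac{\|B\|^2}{\|d\|^2}\le0.
\end{equation}
By \eqref{eq:log}, $A=(f')^{j-1}P[c]e^{G[\xi]}$ and $B=(f')^{j-1}P[c]^2e^{G[\eta]}$ for sequences $\xi$ and $\eta$ with
\begin{align*}
|\xi_n|&=(2+q)u_n+\nu s_n\le(2+q)u_n+2\nu v_n+2\nu\mathbf 1_{\{n\text{ odd}\}},\\
|\eta_n|&=(4+q)u_n-(1-\nu)s_n\le(4\nu+q)u_n+2(1-\nu)\mathbf 1_{\{n\text{ even}\}}.
\end{align*}
De Branges' theorem gives $(f')^{j-1}\ll U$, and hence
\begin{align}
A&\ll U\,P[u]\,\Pi^\nu\,e^{(2+q)G[u]+2\nu G[v]},\label{eq:A}\\
B&\ll U\,P[u]^2\,e^{(4\nu+q)G[u]}\,(1-z^2)^{\nu-1}.\label{eq:B}
\end{align}

\smallskip

\emph{The estimate for $B$.} This is needed only when $\nu>0$. Apply Theorem~\ref{thm:LM}(ii) to the right hand side of \eqref{eq:B}, with $m=2$, $\lambda=4\nu+q$ and $Q=(1-z^2)^{\nu-1}$. We obtain
\begin{equation}\label{eq:estB}
\log\frac{\|B\|^2}{\|d\|^2}
\le-\frac1{\|d\|^2}\left\langle d\left((4\nu+q)V+4\frac{zV'}\Pi\right),d\right\rangle.
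\end{equation}

\smallskip

\emph{The estimate for $A$.} We claim that
\begin{equation}\label{eq:estA}
\log\frac{\|A\|^2}{\|d\|^2}\le-\frac{g}{\|d\|^2}\langle dV,d\rangle,
\end{equation}
and that the inequality is strict if $u_1<1$. Put $E=\Pi^\nu(1-z)^\e\gg0$ and
$$
Y=P[u]\,e^{(2+q-\e)G[u]}\,\Pi^\nu,\qquad Y^*=\frac{k'E}{(1-z)^q}.
$$

We first show that $Y\ll Y^*$. If $0<\nu<\frac12$, then Lemma~\ref{lem:logconcave}(ii) allows us to apply Theorem~\ref{thm:LM}(i) with $m=1$, $\lambda=2+q-\e$, $Q=\Pi^\nu$ and the log-concave factor $1$. By \eqref{eq:W} and Proposition~\ref{prop:positive}(ii), the corresponding series $\Lambda$ is
$$
\frac{2E}{(1-z)^q}\,W\!\left[\frac{\e-q}2\right]\gg0,
$$
and so $Y\ll Y^*$. For the other values of $\nu$ we have $\e=0$. We then take $Q=1$, so that $\Lambda=2(1-z)^{-q}W[-\frac q2]\gg0$, and multiply the resulting majorization by $\Pi^\nu$.

Next let $\sigma=2\nu-\tau\ge0$. Since $Y^*V=(1-z)^{-q}E\Pi T\gg0$, we have
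$$
Y^*\big(e^{\sigma G[1]}-e^{\sigma G[u^2]}\big)
=\sigma Y^*V\int_0^1e^{\sigma(tG[1]+(1-t)G[u^2])}\,dt\gg0.
$$
These two facts, together with \eqref{eq:A} and $v_n\le u_n^2$, give
\begin{equation}\label{eq:chain}
\begin{split}
A&\ll U\,Y\,e^{\sigma G[u^2]}\,e^{\e G[u]+\tau G[v]}
\ll U\,Y^*e^{\sigma G[u^2]}\,e^{\e G[u]+\tau G[v]}\\
&\ll U\,Y^*e^{\sigma G[1]}\,e^{\e G[u]+\tau G[v]}
=e^{\lambda G[b]}\,U\,\Pi^{1+\nu},
\end{split}
\end{equation}
where now
$$
\lambda=2+2\nu+q,\qquad b_n=1-\frac{\e(1-u_n)+\tau(1-v_n)}{\lambda}.
$$
If $g=0$, the last series in \eqref{eq:chain} is $d$, and \eqref{eq:estA} follows. If $g>0$, apply Theorem~\ref{thm:LM}(ii) to the sequence $b$, with $m=0$, $Q=\Pi^\nu$ and the log-concave factor $U\Pi$. Together with Lemma~\ref{lem:scalar} this yields
$$
\log\frac{\|A\|^2}{\|d\|^2}
\le-\sum_{n=1}^\infty\frac{\lambda(1-b_n^2)}n\,\frac{\langle z^nd,d\rangle}{\|d\|^2}
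\le-g\sum_{n=1}^\infty\frac{1-u_n^2}n\,\frac{\langle z^nd,d\rangle}{\|d\|^2},
$$
which is \eqref{eq:estA}. If $u_1<1$, then $Y_1<Y^*_1$. The second majorization in \eqref{eq:chain} is then strict in the coefficient of $z$, and hence \eqref{eq:estA} is strict.

\smallskip

\emph{Conclusion.} If $\nu=0$, then \eqref{eq:goal} is the same as \eqref{eq:estA}. Let $\nu>0$. By the choice of $g$,
$$
\gamma=1-\nu-\frac{(1-\nu)g}{4\nu}=\min\{\nu,1-\nu\}.
$$
By \eqref{eq:estB}, \eqref{eq:estA} and \eqref{eq:W}, the left hand side of \eqref{eq:goal} is at most
$$
-\frac{4\nu}{\|d\|^2}\left\langle\frac d{k'}\,W\!\left[\gamma-\frac q4\right],d\right\rangle
\le-\frac{4\nu}{\|d\|^2}\left\langle\frac{U\,\Pi^\nu}{(1-z)^{2\nu-2\gamma+q}}\cdot\frac{W[\gamma]}{(1-z)^{2\gamma}},\,d\right\rangle.
$$
The first factor in the last pairing has non-negative coefficients because $\gamma\le\nu$. So has the second, by Proposition~\ref{prop:positive}(i) with $\beta=2\gamma\le1$. This proves \eqref{eq:goal}.

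Since $1-\nu>0$, equality in the theorem forces equality in \eqref{eq:estA}, and therefore $u_1\ge1$. As $c_1=f''(0)/4$, Bieberbach's theorem shows that $f$ is a rotation of $k$. Rotations of $k$ clearly give equality. \hfill$\Box$

\end{document}
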